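\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{setup}[thm]{}
\newtheorem{claim}[thm]{Claim}

\newcommand{\cO}{\mathcal O}
\newcommand{\bP}{\mathbb P}
\newcommand{\lrw}{\longrightarrow}

\begin{document}

\title{On the Chow stability of pluricanonical surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the $m$-canonical model of a surface of general type is
Chow stable for all $m\ge 250$. The bound depends neither on the surface
nor on the characteristic, and the canonical model may be singular. It
comes from a sharp estimate for the dimension of a birational linear
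system of given degree. The statement fails for $m=5$.
\end{abstract}

\maketitle

\section*{\rm Introduction}

Let $S$ be a minimal smooth projective surface of general type. For
$m\ge 5$, the system $|mK_S|$ embeds the canonical model of $S$
(\cite{Bo}, \cite{Ek}, \cite{CFHR}). Write $X_m$ for the image. The
stability of pluricanonical models in the sense of geometric invariant
theory has a long history (see \cite{Mu}, \cite{Gi}, \cite{Do},
\cite{WX}). Mumford \cite{Mu} showed that the $m$-canonical model of a
smooth curve of genus $\ge 2$ is Chow stable for every $m\ge 3$.
Gieseker \cite{Gi} then constructed the moduli space of complex surfaces
of general type by proving that $X_m$ is Hilbert stable when $m$ is
large enough in terms of $K_S^2$ and $\chi(\cO_S)$. When $K_S$ is ample,
the Chow stability of $X_m$ for large $m$ also follows from Donaldson's
theorem \cite{Do} and the existence of a K\"ahler--Einstein metric.
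These results leave open how large $m$ has to be, and whether a single
$m$ works for all surfaces, as it does for curves. We know of no
published bound of this kind. Here we give one, and it holds in every
characteristic.

\begin{thm}\label{T:main}
Let $S$ be a minimal smooth projective surface of general type. Then
$X_m$ is Chow stable for all $m\ge 250$.
\end{thm}

The main ingredient says that, among birational linear systems of a
given large degree, none is bigger than a pluricanonical system would be.

\begin{thm}\label{T:dim}
Let $S$ be a minimal smooth projective surface of general type, and let
$\Sigma\subset\bP^r$ be a non-degenerate surface birational to $S$.
Write $\deg\Sigma=s^2K_S^2$ with $s$ real and positive. If $s\ge 50$,
then
$$r+1\le \chi(\cO_S)+\frac{s(s-1)}{2}K_S^2.$$
\end{thm}

When $s$ is an integer, $\Sigma=X_s$ gives equality. We work over an
algebraically closed field of arbitrary characteristic.

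Theorem \ref{T:main} can be restated in terms of a threshold. Set

$m_c(S):=\min\{\,m_0\ge 5\mid X_m$ is Chow stable for all $m\ge m_0\}$;

$m_c:=\sup m_c(S)$, taken over all $S$ and all characteristics.

\noindent Together with the example in Proposition \ref{P:five}, the
theorem gives

\begin{cor}\label{C:mc}
$6\le m_c\le 250$.
\end{cor}

\begin{remark}
We do not determine $m_c$, and we do not expect $250$ to be optimal. A
Chow stable variety has a stable $k$-th Hilbert point for all large $k$
(\cite{Mo}, Corollary 3.5). So Gieseker's theorem also holds in its
original form for every $m\ge 250$. No uniform bound on $k$ is claimed.
\end{remark}

\section{\rm Key lemmas}\label{S:1}

Throughout, $d:=K_S^2$ and $\chi:=\chi(\cO_S)$.

\begin{setup}\label{facts}
We use the following results, which are classical in characteristic $0$.

(a) $H^1(S,-nK_S)=0$ for $n\ge 2$. For $n\ge 5$, the system $|nK_S|$ is
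base point free and embeds the canonical model (\cite{Ek}, Main Theorem;
see also \cite{CFHR}). In particular $h^0(nK_S)=\chi+\frac d2n(n-1)$ for
$n\ge 3$.

(b) $p_g(S)\le \frac d2+2$ (\cite{Li}) and $\chi\ge 1$ (\cite{GSZ}).
Since $\chi\le p_g(S)+1$ is an integer, this gives $1\le\chi\le 3d$.

(c) If a base point free system on a smooth surface defines a birational
morphism, then its general member is an integral curve. Indeed it is
irreducible by Bertini's theorem, and it is generically reduced. It may
be singular. Clifford's inequality $h^0(N)\le\frac12\deg N+1$ holds for
every line bundle $N$ on it with $h^0(N)>0$ and $h^1(N)>0$.
\end{setup}

Let $W\ne 0$ be a space of sections of a line bundle on $S$. Remove the
fixed part of $W$, and then blow up base points, one at a time, until
none is left. We get $\pi:S'\lrw S$ and a divisor
$$P=\pi^*P_0-\sum_{i=1}^b m_iE_i,\qquad m_i\ge 1,$$
such that $\cO_{S'}(P)$ is generated by $W$. Here the $E_i$ are the total
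transforms of the exceptional curves. Thus $E_i\cdot E_j=-\delta_{ij}$
and $K_{S'}=K+\sum E_i$, where $K:=\pi^*K_S$.

\begin{defn}\label{D:sul}
We call $P$ {\it the movable part of} $W$. The non-negative real numbers
$s=s(W)$, $u$ and $l$ are defined by
$$P^2=s^2d,\qquad K\cdot P=ud,\qquad \sum m_i=ld.$$
\end{defn}

Then $K_{S'}\cdot P=(u+l)d$ and $b\le ld$. The Hodge index theorem gives
$s\le u$. For any divisor $B=\pi^*B_0-\sum n_iE_i$ on $S'$ we have
\begin{equation}\label{E:genus}
(K_{S'}+B)\cdot B=K\cdot B+B_0^2-\sum n_i(n_i-1).
\end{equation}

The decomposition used in the next proof is due to Ramanujam \cite{Ra}.

\begin{lemma}\label{L:h1}
Let $B>0$ be an effective divisor on $S'$ with $K\cdot B=\beta d$. Then
$$h^1(\cO_B)\le \frac d2\beta(\beta+3).$$
\end{lemma}
\begin{proof}
Assume first that $h^0(\cO_B)=1$, so that
$h^1(\cO_B)=1+\frac12(K_{S'}+B)\cdot B$. If $\beta>0$, then
$1\le\beta d$ and $B_0^2\le\beta^2d$, and \eqref{E:genus} gives the
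bound. If $\beta=0$, then either $B_0>0$ and $B_0^2<0$, or $B_0=0$ and
some $n_i$ is negative. In both cases \eqref{E:genus} is negative, and
so $h^1(\cO_B)=0$.

Assume now that $h^0(\cO_B)>1$. Fix an integral component $C$ of $B$ and
a section $0\ne\tau\in H^0(\cO_B)$ which vanishes on $C$. Take a maximal
divisor $A$ with $C\le A\le B$ and $\tau|_A=0$, and put $A':=B-A>0$.
Then $\tau$ is a section of $\cO_{A'}(-A)$. By maximality, it vanishes
identically on no integral component of $A'$. Hence the cokernel of
$\tau:\cO_{A'}\lrw\cO_{A'}(-A)$ has finite support, and
$$h^1(\cO_B)\le h^1(\cO_A)+h^1(\cO_{A'}(-A))\le
h^1(\cO_A)+h^1(\cO_{A'}).$$
The function $\beta(\beta+3)$ is superadditive for $\beta\ge 0$, so we
conclude by induction on the sum of the coefficients of $B$.
\end{proof}

We also need Castelnuovo's estimate for quadrics. The general position
theorem can fail in positive characteristic (see \cite{Rat}, where
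Castelnuovo's bound is treated in that setting). So we include a proof,
based on the following theorem of Hou, Leung and Xiang \cite{HLX}. Let
$F\subset F'$ be a finite separable field extension and $0\ne A\subset
F'$ an $F$-subspace. Then
$$\dim_FA^2\ge 2\dim_FA-[F'':F],$$
where $A^2$ is the span of the products and $F''$ is the field
$\{x\in F'\mid xA^2\subset A^2\}$.

\begin{lemma}\label{L:cast}
Let $C\subset\bP^{r-1}$, $r\ge 3$, be a non-degenerate integral curve of
degree $e$, and $U$ the space of linear forms on $C$. Then
$$\dim U^2\ge r+\min\{e,\,2r-3\}.$$
\end{lemma}
\begin{proof}
Let $F$ be the function field of the dual projective space, $h$ the
generic linear form, and $\Gamma$ the divisor of $h$ on $C_F$. The
incidence variety is irreducible and a general hyperplane section is
reduced. So $\Gamma=\operatorname{Spec}F'$ for a separable field
extension $F'/F$ of degree $e$. The variety of triples $(x,y,H)$, where
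$x\ne y$ lie on $C$ and the hyperplane $H$ contains both, is also
irreducible. Hence the Galois group acts doubly transitively on the
geometric points of $\Gamma$, and $F'/F$ has no proper intermediate
field.

Since $h^0(\cO_C)=1$, the scheme $\Gamma$ spans the hyperplane $h=0$.
Thus, after trivializing $\cO_\Gamma(1)$, the image $A\subset F'$ of
$U_F$ has dimension $r-1$. As $F''$ is either $F$ or $F'$, we get
$\dim_FA^2\ge\min\{e,2r-3\}$. The kernel of the surjection
$U_F^2\lrw A^2$ contains $hU_F$, which has dimension $r$.
\end{proof}

\begin{lemma}\label{L:rough}
Let $P$ be as in Definition \ref{D:sul}.

(i) If $P^2=0$, then $h^0(P)\le ud+1$.

(ii) If $P^2>0$, then $h^0(P)\le\frac12P^2+2$.

(iii) If $|P|$ is birational, then
$$h^0(P)\le\max\Bigl\{\frac12P^2-\frac16K_{S'}\cdot P+2,\
\frac13P^2+\frac73\Bigr\}.$$

(iv) If $|P|$ is not birational, then $h^0(P)\le 5ud+1$.
\end{lemma}
\begin{proof}
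(i) This is clear if $P\sim 0$. Otherwise the Stein factorization shows
that $P$ is the pull-back of a divisor of degree $a>0$ under a fibration
onto a curve. So $h^0(P)\le a+1$. A fiber has $K$-degree at least $1$,
whence $a\le ud$.

(ii) If $|P|$ is not birational, it defines a map of degree $\ge 2$ onto
a surface of degree $\ge h^0(P)-2$, and we are done. If $|P|$ is
birational, take a general $C\in|P|$ and set $N:=\cO_C(P)$. Then
$h^0(P)\le h^0(N)+1$. Either $h^0(N)\le\frac12P^2+1$ by Clifford's
inequality, or $h^0(N)=\frac12(P^2-K_{S'}\cdot P)$ by Riemann--Roch.

(iii) Put $r:=h^0(P)-1$. We have $r\ge 3$ because $S$ is not rational,
and $2r-3<P^2$ by (ii). Lemma \ref{L:cast}, applied to the image of $C$,
gives $h^0(N^{\otimes 2})\ge 3r-3$. On the other hand, Riemann--Roch and
Clifford's inequality give
$$h^0(N^{\otimes 2})\le
\max\Bigl\{\frac32P^2-\frac12K_{S'}\cdot P,\ P^2+1\Bigr\}.$$

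(iv) Let $H\in|5K|$ be a general member, which is an integral curve.
Since $|H|$ is birational and $|P|$ is not, $h^0(P-H)=0$. Therefore
$h^0(P)\le h^0(\cO_H(P))\le P\cdot H+1$.
\end{proof}

\section{\rm The case of one birational system}\label{S:2}

In this section $P$ is as in Definition \ref{D:sul}. When
$K_{S'}\cdot P$ is large, Lemma \ref{L:rough} is already sufficient.
When it is small, we bound $h^1(P)$ by the cohomology of a curve of
small degree. That curve is found as in the work of Bombieri \cite{Bo},
Reider \cite{Re} and Sakai \cite{Sa}.

\begin{thm}\label{T:sharp}
If $|P|$ is birational and $s\ge 50$, then
$$h^0(P)\le\chi+\frac d2(s^2-s).$$
\end{thm}
\begin{proof}
Suppose first that $u+l\ge 3s+6$. By Lemma \ref{L:rough}(iii),
$$h^0(P)\le\max\Bigl\{\frac d2(s^2-s)+2-d,\ \frac d3s^2+\frac73\Bigr\}.$$
This implies the assertion, because $2-d\le 1\le\chi$ and $s\ge 50$.

We may thus assume that $u+l\le 3s+6$. Put $\varepsilon:=u+l-s$, so that
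$$0\le l\le\varepsilon\le 2s+6.$$
By Riemann--Roch,
$$h^0(P)\le\chi+\frac d2(s^2-s)-\frac d2\varepsilon+h^1(P).$$
It remains to show that $h^1(P)\le\frac d2\varepsilon$, and we may assume
that $h^1(P)>0$.
\smallskip

Step 1. There is a divisor $B>0$ such that $h^1(P)\le h^1(\cO_B)$ and
\begin{equation}\label{E:min}
(K_{S'}+B-P)\cdot C\ge 0\quad\text{for every component $C$ of $B$.}
\end{equation}

We compute
\begin{align*}
(P-K_{S'}-2K)\cdot(P-2K_{S'}-2K)&=(s^2-7u+12-3l)d-2b\\
&\ge(s^2-7(3s+6))d>0.
\end{align*}
Also $h^2(P-K_{S'}-2K)=0$, since $K\cdot(2K_{S'}+2K-P)=(4-u)d<0$. So
Riemann--Roch provides a divisor $D\in|P-K_{S'}-2K|$. By duality and
\ref{facts}(a),
$$h^1(S',K_{S'}+2K)=h^1(S,-2K_S)=0.$$
Hence $h^1(P)\le h^1(\cO_D(P))$.

Choose a minimal effective divisor $B\le D$ with
$h^1(\cO_B(P))=h^1(\cO_D(P))$. For each component $C$ of $B$, the exact
sequence
$$0\lrw\cO_C(P-B+C)\lrw\cO_B(P)\lrw\cO_{B-C}(P)\lrw 0$$
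shows that $h^1(\cO_C(P-B+C))>0$. By duality on $C$, the line bundle
$\cO_C(K_{S'}+B-P)$ has a non-zero section, which proves \eqref{E:min}.
Finally, a general section of $P$ gives a map $\cO_B\lrw\cO_B(P)$ whose
cokernel has finite support. Thus $h^1(\cO_B(P))\le h^1(\cO_B)$.

Write $K\cdot B=\beta d$. By Lemma \ref{L:h1} we have $\beta>0$, and it
is enough to prove that $\beta(\beta+3)\le\varepsilon$.
\smallskip

Step 2. We have $u-1-2\beta\ge s-5$.
\smallskip

Set $A:=P-K_{S'}-B\sim 2K+(D-B)$. By \eqref{E:min}, $A\cdot C\le 0$ for
every component $C$ of $B$. The divisor $B$ is not big. Otherwise the
positive part $B_+$ of its Zariski decomposition would be nef, big,
effective and supported on $B$, and we would get
$0\ge A\cdot B_+\ge 2K\cdot B_+>0$.

Since $A\cdot B\le 0$ and $2u+3l=3(u+l)-u\le 8s+18$, we have
\begin{align*}
(A-B)^2\ge(A+B)^2&=(s^2-2u+1-2l)d-b\\
&\ge(s^2-8s-17)d\ge(s-5)^2d.
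\end{align*}
The Hodge index theorem now gives $|K\cdot(A-B)|\ge(s-5)d$. If
$K\cdot(A-B)$ were negative, then $B-A$ would be big, and so would $B$.
Therefore $(u-1-2\beta)d=K\cdot(A-B)\ge(s-5)d$.
\smallskip

Step 3. Put $w:=\sqrt{u^2-s^2}$ and $\gamma:=\sqrt{\beta^2+\beta}$. Then
\begin{equation}\label{E:beta}
u\beta-l\le\max\{w\gamma,\ 2\gamma^2\}.
\end{equation}

Write $B=\pi^*B_0-\sum n_iE_i$ and $P\cdot B=\rho d$, where $\rho\ge 0$.
Lower each positive multiplicity by one, that is, set
$$B^*:=B+\sum_{n_i>0}E_i=\pi^*B_0-\sum n_i^*E_i.$$
The $n_i$ are integers, so $(n_i^*)^2\le n_i(n_i-1)$ for all $i$. By
\eqref{E:min}, $(K_{S'}+B)\cdot B\ge\rho d$. Using \eqref{E:genus}, we
obtain
$$(B^*)^2\ge(\rho-\beta)d,\qquad K\cdot B^*=\beta d,\qquad
P\cdot B^*\le(\rho+l)d.$$
The classes $P-uK$ and $B^*-\beta K$ lie in the negative definite space
$K^\perp$, and
$$-(P-uK)^2=w^2d,\qquad 0\le-(B^*-\beta K)^2\le(\gamma^2-\rho)d.$$
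Their product is $P\cdot B^*-u\beta d$. So the Cauchy--Schwarz inequality
yields
$$u\beta-l\le\rho+w\sqrt{\gamma^2-\rho}.$$
Let $w':=\max\{w,2\gamma\}$. Since
$\sqrt{\gamma^2-\rho}\le\gamma-\frac{\rho}{2\gamma}$, the right hand side
is at most $\rho+w'(\gamma-\frac{\rho}{2\gamma})\le w'\gamma$.
\smallskip

Step 4. The conclusion.
\smallskip

Put $x:=\varepsilon/s$, so that $0\le x\le 2.12$. We claim that
$\beta\le x(x+2)$.

If $u\beta-l\le 2\gamma^2$, then $\beta(u-2-2\beta)\le l$. By Step 2,
$\beta\le l/(s-6)\le 2x$.

Otherwise $0<u\beta-l\le w\gamma$ by \eqref{E:beta}. Squaring gives
$$u^2\beta^2-2ul\beta\le(u^2-s^2)(\beta^2+\beta).$$
Hence
$$s^2\beta\le u^2-s^2+2ul\le(s+\varepsilon)^2-s^2=s^2x(x+2),$$
and the claim holds again.

It follows that $\beta\le 4.12\,x<8.74$, and so
$$\beta(\beta+3)\le 4.12\cdot 11.74\,x\le 50x\le\varepsilon.\qedhere$$
\end{proof}

Theorem \ref{T:dim} follows by taking for $W$ the space of linear forms
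on $\Sigma$. Indeed $|P|$ is then birational, $P^2=\deg\Sigma$ and
$r+1\le h^0(P)$.

\section{\rm The case of a weighted flag}\label{S:3}

For $m\ge 5$, put $V:=H^0(S,mK_S)$ and $N:=\dim V=\chi+\frac d2(m^2-m)$.
Let $R=\bigoplus R_k$ be the homogeneous coordinate ring of $X_m$, that
is, the algebra generated by $V$. Then
$\dim R_k=\frac12m^2dk^2+O(k)$.

\begin{setup}\label{crit}
Take a basis $x_1,\dots,x_N$ of $V$ and integer weights
$$0=w_1\le w_2\le\dots\le w_N=T,\qquad T>0.$$
Let $w(k)$ be the largest total weight of a basis of $R_k$ made of
monomials in the $x_i$. Mumford's criterion (\cite{Mu}, Theorem 2.9 and
Proposition 2.11, applied to the weights $T-w_i$) says that $X_m$ is Chow
stable if and only if
\begin{equation}\label{E:crit}
\lim_{k\to\infty}\frac{w(k)}{k\dim R_k}>\frac1N\sum_{i=1}^Nw_i
\end{equation}
for every such weighted basis. It is Chow unstable if the reverse strict
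inequality holds for one of them.

For real $t$ and $\mu$, let $W_t\subset V$ be spanned by the $x_i$ with
$w_i\ge t$, and let $R_k^\mu\subset R_k$ be spanned by the monomials of
weight $\ge\mu$. Then
\begin{equation}\label{E:int}
\sum w_i=\int_0^T\dim W_t\,dt,\qquad
w(k)=k\int_0^T\dim R_k^{kt}\,dt.
\end{equation}
\end{setup}

Assume that $m\ge 250$. For $0\le s\le m$, define
\begin{align*}
\Phi(s)&:=\max\Bigl\{md+1,\ \ \min\bigl\{\tfrac d2s^2,\,5md\bigr\}+2,\ \
\chi+\tfrac d2(s^2-s)\Bigr\},\\
G(s)&:=\frac{N}{m^2}s^2-\Phi(s).
\end{align*}
The third term of $\Phi$ increases for $s\ge 1$ and is smaller than the
first one for $s\le 1$. So $\Phi$ is non-decreasing. Moreover
$\Phi(m)=N$ and $G(m)=0$.

\begin{claim}\label{C:Phi}
Every subspace $0\ne W\subset V$ satisfies $s(W)\le m$ and
$\dim W\le\Phi(s(W))$.
\end{claim}
\begin{proof}
Since $mK-P$ is linearly equivalent to an effective divisor,
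$s\le u\le m$. If $P^2=0$, apply Lemma \ref{L:rough}(i). If $|P|$ is
birational and $s\ge 50$, apply Theorem \ref{T:sharp}. In the remaining
cases $h^0(P)\le\frac d2s^2+2$ by Lemma \ref{L:rough}(ii), and we only
need to see that $h^0(P)\le 5md+2$. If $|P|$ is not birational, this
follows from Lemma \ref{L:rough}(iv). If $s<50$, it follows from
$\frac12s^2<1250\le 5m$.
\end{proof}

The function $G$ is negative near $0$. The next claim shows that its
positive part outweighs this.

\begin{claim}\label{C:I}
$I(z):=\int_z^mG(s)\,ds$ is positive for all $0\le z<m$.
\end{claim}
\begin{proof}
Put $s_1:=\sqrt{10m}+1$. For $s_1\le s<m$ we have $s^2-s\ge 10m+50$, so
the third term of $\Phi$ is the largest. Since $\chi\le 3d$, we get
$$G(s)=\Bigl(1-\frac sm\Bigr)
\Bigl(\frac{ds}2-\chi\Bigl(1+\frac sm\Bigr)\Bigr)>0.$$
This proves the claim for $z\ge s_1$. It also shows that
$$G(s)\ge d\Bigl(\frac s2-\frac{s^2}{2m}-3\Bigr)
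\qquad(s_1\le s\le m).$$
For every $s$ we have
$\Phi(s)\le d\bigl(\frac12s^2+3+\max\{m-\frac12s^2,0\}\bigr)$, and hence
$$G(s)\ge-d\Bigl(\frac{s^2}{2m}+3+\max\Bigl\{m-\frac{s^2}2,0\Bigr\}\Bigr).$$
We integrate this negative lower bound over the whole of $[0,s_1]$, and
the previous one over $[s_1,m]$. For $z<s_1$ this gives
$$\frac{I(z)}{md}\ge\frac m{12}-\frac23\sqrt{2m}-3-\frac{s_1^2}{4m}.$$
The right hand side increases with $m$ for $m\ge 250$. At $m=250$ it is
larger than $20.83-14.91-3-2.61>0$.
\end{proof}

Now fix a weighted basis as in \ref{crit}. Let $\sigma$ be the least
concave function on $[0,T]$ with $\sigma(w_i)\ge s(W_{w_i})$ for all $i$.
It is piecewise linear, and $\sigma(t)=s(W_t)$ at each of its vertices,
including $0$ and $T$. It takes its maximum $m$ at $t=0$, so it is
non-increasing. Each $W_t$ with $0\le t\le T$ equals $W_{w_i}$ for some
$w_i\ge t$. Hence $s(W_t)\le\sigma(t)$, and Claim \ref{C:Phi} gives
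\begin{equation}\label{E:upper}
\dim W_t\le\Phi(\sigma(t))\qquad(0\le t\le T).
\end{equation}

To estimate $w(k)$ from below, we multiply two members of the flag, as
Mumford \cite{Mu} and Gieseker \cite{Gi} do. The resulting concavity is
familiar from the theory of filtered linear series \cite{BC}.

\begin{claim}\label{C:lower}
$\displaystyle\lim_{k\to\infty}\frac{w(k)}{k\dim R_k}\ge
\frac1{m^2}\int_0^T\sigma(t)^2\,dt$.
\end{claim}
\begin{proof}
Let $t_1<t_2$ be consecutive vertices of $\sigma$, and let $t_1<t<t_2$.
Pull back the movable parts $P_1$, $P_2$ of $W_{t_1}$, $W_{t_2}$ to a
common smooth model. Take positive integers $a_1$, $a_2$ such that
$$a_1t_1+a_2t_2>nt,\qquad\text{where }n:=a_1+a_2+1.$$
Consider the space $U:=V\cdot W_{t_1}^{a_1}\cdot W_{t_2}^{a_2}\subset R_n$.
Once its fixed part is removed, it generates the line bundle of
$Q:=mK+a_1P_1+a_2P_2$. The factor $V$ makes the resulting morphism
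birational. So its image has degree $Q^2$, and
$\dim U^j=\frac12Q^2j^2+O(j)$. The divisors $K$, $P_1$, $P_2$ are nef, so
the Hodge index theorem gives
$$Q^2\ge(a_1P_1+a_2P_2)^2\ge d\,(a_1\sigma(t_1)+a_2\sigma(t_2))^2.$$
For large $k$ and $j:=\lfloor k/n\rfloor$, we have
$x_1^{k-jn}U^j\subset R_k^{kt}$. Therefore
$$\liminf_{k\to\infty}\frac{\dim R_k^{kt}}{\dim R_k}\ge\frac1{m^2}
\Bigl(\frac{a_1\sigma(t_1)+a_2\sigma(t_2)}n\Bigr)^2.$$
Let $a_1$, $a_2$ tend to infinity in such a way that $(a_1t_1+a_2t_2)/n$
tends to $t$ from above. Since $\sigma$ is linear on $[t_1,t_2]$, the
right hand side tends to $\sigma(t)^2/m^2$. The claim now follows from
\eqref{E:int} and Fatou's lemma.
\end{proof}

\begin{claim}\label{C:end}
$\displaystyle\frac N{m^2}\int_0^T\sigma(t)^2\,dt>\sum w_i$.
\end{claim}
\begin{proof}
If $\sigma$ is constant, the left hand side is $NT$. This exceeds
$\sum w_i$ because $w_1=0<T$.

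Otherwise, by \eqref{E:int} and \eqref{E:upper}, it suffices to show that
$\int_0^TG(\sigma(t))\,dt>0$. An initial interval on which $\sigma=m$
contributes nothing, since $G(m)=0$. Number the other linear pieces of
$\sigma$ by $j=1,\dots,q$. On the $j$-th piece, $\sigma$ decreases from
$z_{j-1}$ to $z_j$ with slope $-1/c_j$, where $z_0=m$. Concavity means
that $c_1\ge\dots\ge c_q>0$. Put $c_{q+1}:=0$. Then
$$\int_0^TG(\sigma(t))\,dt=\sum_{j=1}^qc_j\bigl(I(z_j)-I(z_{j-1})\bigr)
=\sum_{j=1}^q(c_j-c_{j+1})I(z_j),$$
which is positive by Claim \ref{C:I}.
\end{proof}

Claims \ref{C:lower} and \ref{C:end} give \eqref{E:crit}. This proves
Theorem \ref{T:main}. The lower bound in Corollary \ref{C:mc} comes from
the following example.

\begin{prop}\label{P:five}
Let $S\subset\bP(1,1,2,5)$ be a smooth complex surface of degree $10$.
Then $X_5$ is Chow unstable.
\end{prop}
\begin{proof}
Here $d=1$, and $h^0(jK_S)=1,2,4,6,9,13$ for $j=0,\dots,5$. Fix
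$0\ne x\in H^0(K_S)$. Choose a weighted basis of $V$ such that
$W_j=x^jH^0((5-j)K_S)$ for $j=0,\dots,5$. Then
$$\sum w_i=9+6+4+2+1=22.$$
A monomial of weight $\mu$ is divisible by $x^\mu$, so
$$w(k)\le\sum_{j=0}^{5k-1}h^0(jK_S)=\frac{(5k)^3}6+O(k^2).$$
Thus the limit in \eqref{E:crit} is at most $\frac53$, which is smaller
than $\frac{22}{13}$.
\end{proof}

\end{document}
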